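\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Sarason's problem on the unit ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Toeplitz products, Bergman and Hardy spaces, two-weight inequalities, reproducing kernels}

\begin{abstract}
We characterise the bounded Toeplitz products on the Hardy space and on the weighted Bergman spaces of the unit ball of $\C^n$, in every dimension. The criterion is Sarason's condition together with two tests on reproducing kernels. It also characterises the two-weight inequality for the Bergman projection of the ball, for arbitrary measures. For $n\ge2$ we give explicit counterexamples to Sarason's conjecture and to the equivalence with the maximal Bergman projection that holds on the disc.
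\end{abstract}
\maketitle

\section{Introduction}

Let $\B$ be the open unit ball of $\C^n$. For $\gamma>n$ let $v$ be the probability measure on $\B$ with density proportional to $(1-|z|^2)^{\gamma-n-1}$, and for $\gamma=n$ let $v$ be normalised surface measure on $\partial\B$. Let $\HH_\gamma$ be the closure of the holomorphic polynomials in $L^2(v)$. This is the Hardy space when $\gamma=n$ and the Bergman space when $\gamma=n+1$. Its reproducing kernel is
$$K(z,w)=k_w(z)=(1-\ip zw)^{-\gamma}.$$
For a finite complex measure $\mu$ on $\overline\B$ we write
$$P\mu(z)=\int K(z,w)\,d\mu(w),\qquad z\in\B.$$
Given $f,g\in\HH_\gamma$, the Toeplitz product is
$$T_fT_g^*h=f\,P(\bar gh\,v),\qquad h\in L^2(v).$$
The right side is always holomorphic. Its norm is taken to be infinite if it is not in $\HH_\gamma$. Sarason \cite{Sa} asked when $T_fT_g^*$ is bounded on $\HH_\gamma$, and proposed the following answer for the Hardy and Bergman spaces of the disc.

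\begin{conjecture}[Sarason]
$T_fT_g^*$ is bounded if and only if
\begin{equation}\label{sar}
b_{f,g}:=\sup_{a\in\B}\,(1-|a|^2)^\gamma\|fk_a\|\,\|gk_a\|<\infty.
\end{equation}
\end{conjecture}

The square of the expression in \eqref{sar} is the product of the Berezin transforms of $|f|^2$ and $|g|^2$. By an observation of Cruz-Uribe \cite{Cr}, Sarason's question is a two-weight problem for $P$, with the measures $\sigma=|g|^2v$ and $\omega=|f|^2v$.

On the disc the question has been answered. For the Hardy space, Nazarov \cite{Na} disproved the conjecture, and a characterisation follows from the two-weight theorem for the Hilbert transform of Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU,La}. For the Bergman space, Aleman, Pott and Reguera \cite{APR} disproved the conjecture and showed that $T_fT_g^*$ is bounded exactly when the positive operator
$$P^+_{f,g}h(z)=|f(z)|\int|K(z,w)|\,|g(w)|h(w)\,dv(w)$$
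is bounded on $L^2(v)$. Testing conditions for positive operators then apply.

On the Bergman spaces of the ball, Park \cite{Pa} and Stroethoff and Zheng \cite{SZ} proved that \eqref{sar} is necessary, and that its version with exponent $2+\eps$ is sufficient. We know of no earlier characterisation in any dimension $n\ge2$. Our main results are as follows.

\begin{theorem}\label{t.main}
Let $n\ge1$, $\gamma\ge n$ and $f,g\in\HH_\gamma$. The following are equivalent.
\begin{enumerate}
\item $T_fT_g^*$ is bounded on $\HH_\gamma$.
\item $b_{f,g}<\infty$, and there is a constant $\tau$ such that, for all $a\in\B$,
$$\|T_fT_g^*(gk_a)\|\le\tau\|gk_a\|,\qquad\|T_gT_f^*(fk_a)\|\le\tau\|fk_a\|.$$
\end{enumerate}
With the best $\tau$, we have $\|T_fT_g^*\|\simeq b_{f,g}+\tau$, with constants depending only on $n$ and $\gamma$.
\end{theorem}

The weights need not come from holomorphic functions.

\begin{theorem}\label{t.meas}
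Let $n\ge1$, $\gamma>0$, and let $\sigma,\omega$ be finite positive Borel measures on $\B$. The operator $u\mapsto P(u\sigma)$ is bounded from $L^2(\sigma)$ to $L^2(\omega)$ if and only if there are constants $b,\tau$ such that, for all $a\in\B$,
\begin{gather}
(1-|a|^2)^\gamma\|k_a\|_{L^2(\sigma)}\|k_a\|_{L^2(\omega)}\le b,\label{ber}\\
\|P(k_a\sigma)\|_{L^2(\omega)}\le\tau\|k_a\|_{L^2(\sigma)},\qquad
\|P(k_a\omega)\|_{L^2(\sigma)}\le\tau\|k_a\|_{L^2(\omega)}.\label{rkt}
\end{gather}
Its norm is comparable to the best value of $b+\tau$.
\end{theorem}

In higher dimensions the tests cannot be omitted, and they cannot be replaced by tests on the positive operator.

\begin{theorem}\label{t.false}
For all $n\ge2$ and $\gamma\ge n$ there are $f,g\in\HH_\gamma$ with $b_{f,g}<\infty$ for which $T_fT_g^*$ is unbounded.
\end{theorem}

\begin{theorem}\label{t.plus}
For all $n\ge2$ there are $f,g$ in the Bergman space of $\B$ for which $T_fT_g^*$ is bounded and $P^+_{f,g}$ is unbounded.
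\end{theorem}

Earlier cases of the problem in Theorem \ref{t.meas} include $\sigma=\omega$ \cite{Tc,VW}, and $n=\gamma=1$ with one measure on the circle \cite{LSSUW}. In these works one tests on balls or Carleson boxes. For $n=\gamma=1$, Theorem \ref{t.main} is a version of the theorem of \cite{LSSU,La} with kernels in place of intervals.

Theorem \ref{t.plus} shows that the method of \cite{APR} is unavailable for $n\ge2$: the cancellation of the kernel has to be used. The method of \cite{LSSU,La} derives an energy condition from the testing conditions. Its extensions to higher dimensions assume something about the dimension or the support of the measures \cite{LW,LSSW}, and the energy condition is not necessary in general \cite{Saw1}.

We do not use an energy condition. We approximate the kernel to high order by polynomials, and split the operator into two parts. The part orthogonal to the polynomials is estimated directly. The polynomial part is reduced to testing on one polynomial at a time. At most of the relevant scales such a polynomial is small in $L^2(\omega)$ compared with its supremum, so we can factor it out. This lowers the dimension of the space of polynomials, and the proof ends by induction.

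Several tools are borrowed. Polynomial moment conditions were brought into two-weight theory in \cite{RSW,Saw2}. The splitting of the operator follows the theory of well localised operators \cite{NTV2,BCTW}. Lemma \ref{l.ct} is due to Culiuc and Treil \cite{CT}. The use of random cubes comes from \cite{NTV1,HM}. The main new steps are Lemmas \ref{l.orth}, \ref{l.reduce} and \ref{l.local}.

Section \ref{s.model} treats a dyadic model, and Section \ref{s.sphere} transfers the result to the sphere. Theorems \ref{t.main} and \ref{t.meas} are proved in Section \ref{s.kernel}. The counterexamples, in Sections \ref{s.false} and \ref{s.plus}, can be read independently of the rest.

\section{A dyadic model}\label{s.model}

Let $\sigma,\omega$ be finite measures on a set $I_0$. Take finitely many finite measurable partitions of $I_0$, starting with $\{I_0\}$, each refining the one before. Their elements are called cubes. Cubes of different generations are regarded as distinct, and $I\subset L$ means that $I$ is $L$ or a descendant of $L$. In that case $d(L,I)$ is the number of generations between them. The parent of $I$ is $\hat I$, and each cube has a length $\ell(I)>0$, with $\ell(I)=\ell(\hat I)/2$. Fix $s>0$ and assume that
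\begin{equation}\label{a2}
\sigma(L)\omega(L)\le\ell(L)^{2s}\quad\text{for all cubes }L.
\end{equation}
Put $y_L=\sigma(L)\ell(L)^{-s}$, so that $y_L^2\omega(L)\le\sigma(L)$.

In this section and the next, $f$ is any function in $L^2(\sigma)$. Its $\sigma$-average on $I$ is $f_I$, with $f_I=f_{\hat I}$ if $\sigma(I)=0$. We set
$$D_If=f_I-f_{\hat I},\qquad D_{I_0}f=f_{I_0},\qquad\Delta_Kf=\sum_{\hat I=K}(D_If)1_I.$$
A nonnegative sequence $(\mu_K)$ is \emph{Carleson} if $\sum_{K\subset I}\mu_K\lesssim\sigma(I)$ for all $I$. The Carleson embedding theorem then gives $\sum_K\mu_K|f_K|^2\lesssim\|f\|^2$.

The model also involves a finite set $\mathcal J$ of indices. Each index $J$ is attached to a cube $Q_J$ and has a mass $\omega_J\ge0$, with $\sum_{J:Q_J=Q}\omega_J\le\omega(Q)$. We write $J\subset I$ if $Q_J\subset I$, and $d(I,J)=d(I,Q_J)$.

Finally, let $\mathcal V$ be a complex vector space with a finite-dimensional subspace $V$. Each index carries a seminorm $[\,\cdot\,]_J$ on $\mathcal V$, each cube a seminorm $[\,\cdot\,]_I$ on $V$, and each cube $I\ne I_0$ a vector $\phi_I\in\mathcal V$. We assume the following, for some constants $C_0,M\ge1$.
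\begin{itemize}
\item[(M1)] If $q\in V$, $I\subset L$ and $J\subset L$, then $[q]_I\le C_02^{-d(L,I)}[q]_L$ and
$$C_0^{-1}2^{-Md(L,J)}[q]_L\le[q]_J\le C_02^{-d(L,J)}[q]_L.$$
\item[(M2)] If $K\subset I\ne I_0$, there is $q_{I,K}\in V$, with $q_{I,I}=0$, such that
$$[\phi_I-q_{I,K}]_J\le C_0\,y_{\hat I}\,2^{-(s+1)d(I,K)-d(K,J)/4}\quad\text{for all }J\subset K.$$
\end{itemize}
These assumptions are inherited by the part of the model below any cube. In the application, $V$ consists of polynomials and the seminorms are oscillations.

\begin{definition}
A \emph{system} consists of linear functionals $e_J$ on $\mathcal V$ and numbers $c_{I,J}$, for $J\subset I$, such that
$$|e_J(\phi)|\le\omega_J^{1/2}[\phi]_J,\qquad c_{\hat I,J}-c_{I,J}=e_J(\phi_I),\qquad\sum_{J\subset I}|c_{I,J}|^2\le\sigma(I).$$
We regard $c_I=(c_{I,J})_{J\subset I}$ and $\e_I(\phi)=(e_J(\phi))_{J\subset I}$ as vectors in $\ell^2(\mathcal J)$, and define
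$$\Gamma f=\sum_I(D_If)\,c_I.$$
\end{definition}

\begin{theorem}\label{t.model}
For every system, the norm of $\Gamma:L^2(\sigma)\to\ell^2(\mathcal J)$ is bounded by a constant depending only on $s$, $C_0$, $M$ and $\dim V$.
\end{theorem}

Implicit constants in this section depend only on these four numbers.

\subsection{The part orthogonal to $V$}

Let $\Pi_I$ be the orthogonal projection of $\ell^2(\mathcal J)$ onto $\e_I(V)$, and let $1_I$ denote restriction to the indices $J\subset I$. The space
$$\ell^2(\{J:Q_J=K\})\oplus\bigoplus_{\hat I=K}\e_I(V)$$
contains $\e_K(V)$. Let $W_K$ be the projection onto the orthogonal complement of $\e_K(V)$ in this space. The $W_K$ have mutually orthogonal ranges, and
\begin{equation}\label{alpert}
1_I=\Pi_I+\sum_{K\subset I}W_K,\qquad\Pi_I=1_I(\Pi_{\hat I}+W_{\hat I}).
\end{equation}

\begin{lemma}\label{l.orth}
The operator $\Gamma_1f=\sum_I(D_If)(c_I-\Pi_Ic_I)$ satisfies $\|\Gamma_1\|\lesssim1$.
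\end{lemma}

\begin{proof}
For $K\subset I$ put $u_{I,K}=W_Kc_I$. Then $\sum_K\|u_{I,K}\|^2\le\sigma(I)$ and
$$\|\Gamma_1f\|^2=\sum_K\|x_K\|^2,\qquad x_K=\sum_{I\supset K}(D_If)u_{I,K}.$$
For $K\subset I$ and $L=\hat I$, put $v_{L,K}=u_{L,K}-u_{I,K}$. Since $W_K$ annihilates $\e_K(V)$, we have $v_{L,K}=W_K\e_K(\phi_I-q_{I,K})$. Hence (M2) gives
\begin{equation}\label{vest}
\|v_{L,K}\|\lesssim2^{-(s+1)d(L,K)}y_L\,\omega(K)^{1/2}.
\end{equation}

Call a cube $S$ a \emph{record} if $\sigma(S)\ell(S)^{-2s-1}\ge\sigma(L)\ell(L)^{-2s-1}$ for all $L\supset S$. Let $\pi(K)$ be the smallest record containing $K$. Fix a record $S$. If $L\supset S$, then
$$y_L^2\omega(S)\le\sigma(L)\le2^{(2s+1)d(L,S)}\sigma(S).$$
With \eqref{vest} and the Cauchy--Schwarz inequality this gives, for any numbers $a_L$,
\begin{equation}\label{above}
\sum_{K\subset S}\Bigl\|\sum_{L\supsetneq S}a_Lv_{L,K}\Bigr\|^2\lesssim\sigma(S)\sum_{L\supsetneq S}2^{-d(L,S)/2}|a_L|^2.
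\end{equation}
If instead $\pi(L)=S$, then $\sigma(L)\le2^{-(2s+1)d(S,L)}\sigma(S)$. Applying \eqref{a2} to $S$, we get $y_L^2\omega(L)\le2^{-d(S,L)}\sigma(L)$. So for numbers $a_L$ that vanish unless $\pi(L)=S$,
\begin{equation}\label{below}
\sum_K\Bigl\|\sum_{L\supsetneq K}a_Lv_{L,K}\Bigr\|^2\lesssim\sum_L|a_L|^2y_L^2\omega(L)\le\sum_L2^{-d(S,L)}|a_L|^2\sigma(L).
\end{equation}

Summation by parts gives $x_K=f_Ku_{K,K}+\sum_{L\supsetneq K}f_Lv_{L,K}$. Also $u_{I_0,K}=u_{K,K}+\sum_{L\supsetneq K}v_{L,K}$. Therefore, with $S=\pi(K)$,
\begin{align*}
x_K={}&f_Su_{I_0,K}+\sum_{L\supsetneq S}(f_L-f_S)v_{L,K}\\
&+(f_K-f_S)u_{K,K}+\sum_{K\subsetneq L\subset S}(f_L-f_S)v_{L,K}.
\end{align*}
We estimate the square sums of the four terms in turn.

For $K\subset S$ we have $u_{I_0,K}=u_{S,K}+\sum_{L\supsetneq S}v_{L,K}$. By \eqref{above}, $\sum_{K\subset S}\|u_{I_0,K}\|^2\lesssim\sigma(S)$ for every record $S$. Thus the numbers $\sum_{\pi(K)=S}\|u_{I_0,K}\|^2$, indexed by the records, form a Carleson sequence. This bounds the first term.

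By \eqref{above} and the orthogonality of martingale differences, the second term contributes at most a constant times
$$\sum_{d\ge1}2^{-d/2}\sum_{d(L,S)=d}|f_S-f_L|^2\sigma(S)\le\sum_{d\ge1}2^{-d/2}d\,\|f\|^2.$$

For the last two terms put $f^S=\sum_{\pi(K)=S}\Delta_Kf$. Then $\sum_S\|f^S\|^2\le\|f\|^2$, and $(f^S)_K=f_K-f_S$ when $\pi(K)=S$. If $K\subset I$ and $\pi(K)=\pi(I)=S$, we write $u_{K,K}=u_{I,K}-\sum_{K\subsetneq L\subset I}v_{L,K}$. Then \eqref{below} shows that $(\|u_{K,K}\|^2)_{\pi(K)=S}$ is a Carleson sequence, uniformly in $S$. So the third term, summed over $\pi(K)=S$, is $\lesssim\|f^S\|^2$. By \eqref{below} the fourth term has the same bound.
\end{proof}

\subsection{The part in $V$}

The next lemma is a form of the matrix Carleson embedding theorem of \cite{CT}. For completeness we give a proof, along the lines of theirs.

\begin{lemma}\label{l.ct}
Let $H_K$ be nonnegative Hermitian forms on $V$ such that
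$$\widetilde H_I(q):=\sum_{K\subset I}H_K(q)\le\|\e_I(q)\|^2\quad\text{for all $I$ and $q$}.$$
Let $g\in\ell^2(\mathcal J)$ and $\Pi_Kg=\e_K(q_K)$. Then $\sum_KH_K(q_K)\lesssim\|g\|^2$.
\end{lemma}

\begin{proof}
For $t>0$ let $\Phi_K$ be the minimum of $\|1_Kg-\e_K(q)\|^2+t\widetilde H_K(q)$ over $q\in V$, attained at $q_K(t)$. Then $\Phi_K\ge tH_K(q_K(t))+\sum_{\hat I=K}\Phi_I$. Hence
$$t\sum_KH_K(q_K(t))\le\Phi_{I_0}\le\|g\|^2.$$
Modulo the kernel of $\e_K$, diagonalise $\widetilde H_K$ with respect to $\|\e_K(\cdot)\|^2$. The eigenvalues $\mu_i$ lie in $[0,1]$. The coordinates of $q_K(t)$ are those of $q_K$ divided by $1+t\mu_i$. Thus $q_K(t)\prod_i(1+t\mu_i)$ is a polynomial in $t$ of degree less than $\dim V$, with value $q_K$ at $0$. Lagrange interpolation gives $H_K(q_K)\lesssim\sum_{t=1}^{\dim V}H_K(q_K(t))$.
\end{proof}

\begin{lemma}\label{l.reduce}
Suppose that all $e_J$ vanish on a subspace $Z\subset V$. Suppose also that Theorem \ref{t.model} holds, with constant $C'\ge1$, for systems whose functionals vanish on a subspace of $V$ of larger dimension. Let $q\in V$ and $0<\eps<1$, and let $f$ be supported on a cube $K_0$ and have mean zero. Then
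$$|\ip{\Gamma f}{\e_{K_0}(q)}|\le\bigl(\eps\|\Gamma\|+CC'/\eps\bigr)\|f\|\,\|\e_{K_0}(q)\|.$$
\end{lemma}

\begin{proof}
Only cubes and indices below $K_0$ occur in this proof. We may assume $\e_{K_0}(q)\ne0$. Put
$$t_J=\inf_{z\in Z}[q+z]_J,\quad t_L=\inf_{z\in Z}[q+z]_L,\quad\nu_J=|e_J(q)|^2,\quad\nu(L)=\sum_{J\subset L}\nu_J.$$
The inequalities (M1) hold for $t_J$ and $t_L$, and $\nu_J\le\omega_Jt_J^2$. It follows that all $t_J$ are positive and that $\nu(L)\lesssim t_L^2\omega(L)$. Define
$$\eta_L=\frac{\nu(L)}{t_L^2\omega(L)}\lesssim1,$$
with $\eta_L=0$ if $\nu(L)=0$. Let $\theta=1/(16M)$. The lower bound in (M1) gives
\begin{equation}\label{eta1}
\sum_{J\subset L}2^{-d(L,J)/4}\frac{\nu_J}{t_J^2}\lesssim\omega(L)\sum_{d\ge0}2^{-d/4}\min(1,2^{2Md}\eta_L)\lesssim\eta_L^\theta\,\omega(L).
\end{equation}

Next consider the cubes with $2^{-i-1}<\eta_L\le2^{-i}$, and let $L_0$ be maximal among them. By (M1), the sum of $\nu(L)$ over those below $L_0$ is at most
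$$2^{-i}\sum_{L\subset L_0}t_L^2\omega(L)\lesssim2^{-i}t_{L_0}^2\omega(L_0)\lesssim\nu(L_0).$$
Summing over $L_0$, and then over $i$ with the factor $2^{-i\theta}$, gives $\sum_L\eta_L^\theta\nu(L)\le C_1\nu(K_0)$. Call $L$ \emph{kept} if
$$\sum_{L\subset L'\subset K_0}\eta_{L'}^\theta\le C_1\eps^{-2},$$
and let $\mathcal G=\{J:Q_J\text{ is kept}\}$. By Chebyshev's inequality,
\begin{equation}\label{cheb}
\sum_{J\notin\mathcal G}\nu_J\le\eps^2\nu(K_0).
\end{equation}
Ancestors of kept cubes are kept. The sequence $(\eta_L^\theta\sigma(L))_{L\text{ kept}}$ is Carleson with constant $C_1\eps^{-2}$.

By the Hahn--Banach theorem there are linear functionals $\lambda_J$ on $\mathcal V$ with $\lambda_J(q)=1$, $\lambda_J|_Z=0$ and $|\lambda_J(\phi)|\le[\phi]_J/t_J$. For $J\in\mathcal G$ define
$$e'_J=e_J-e_J(q)\lambda_J,\qquad c''_{I,J}=e_J(q)\sum_{Q_J\subset K\subsetneq I}\lambda_J(\phi_K),\qquad c'_{I,J}=c_{I,J}-c''_{I,J}.$$
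For $J\notin\mathcal G$ let all three be zero. Then $e'_J$ vanishes on $Z+\C q$, and
$$|e'_J(\phi)|\le2\omega_J^{1/2}[\phi]_J,\qquad c'_{\hat I,J}-c'_{I,J}=e'_J(\phi_I).$$
By (M2) with $K=I$, we have $|\lambda_J(\phi_I)|\lesssim y_{\hat I}2^{-d(\hat I,J)/4}/t_J$. The Cauchy--Schwarz inequality and \eqref{eta1} give, for any numbers $a_L$,
\begin{equation}\label{err}
\sum_{J\in\mathcal G}\nu_J\Bigl|\sum_{Q_J\subset K\subsetneq K_0}a_{\hat K}\lambda_J(\phi_K)\Bigr|^2\lesssim\sum_{L\text{ kept}}|a_L|^2\eta_L^\theta\sigma(L).
\end{equation}

Taking $a_L=1$ for $L\subset I$ and $a_L=0$ otherwise gives $\|c''_I\|^2\lesssim\eps^{-2}\sigma(I)$. Hence $(e',c')$, multiplied by $\eps/C$, is a system below $K_0$. By hypothesis, $\|\sum_I(D_If)c'_I\|\lesssim C'\|f\|/\eps$. Taking $a_L=f_L$ in \eqref{err} gives $\|\sum_I(D_If)c''_I\|\lesssim\|f\|/\eps$. Together, these bound the restriction of $\Gamma f$ to $\mathcal G$. By \eqref{cheb}, the other indices contribute at most $\eps\|\Gamma\|\,\|f\|\,\|\e_{K_0}(q)\|$ to the inner product.
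\end{proof}

\begin{proof}[Proof of Theorem \ref{t.model}]
Let $Z\subset V$ be a subspace on which all $e_J$ vanish. We use downward induction on $\dim Z$, ending with $Z=\{0\}$. If $Z=V$, then $\Pi_I=0$ and Lemma \ref{l.orth} applies.

Otherwise let $C'$ be the constant obtained so far, and fix $g\in\ell^2(\mathcal J)$. By \eqref{alpert},
\begin{align*}
\ip{(\Gamma-\Gamma_1)f}g={}&f_{I_0}\ip{c_{I_0}}{\Pi_{I_0}g}+\sum_{I\ne I_0}(D_If)\ip{c_I}{1_IW_{\hat I}g}\\
&+\sum_K\ip{\Gamma\Delta_Kf}{\Pi_Kg}.
\end{align*}
The first two terms are $O(\|f\|\|g\|)$, since $\|c_I\|^2\le\sigma(I)$. The third is at most $\|f\|(\sum_KH_K(q_K))^{1/2}$, where
$$H_K(q)=\|\Delta_K\Gamma^*\e_K(q)\|^2,\qquad\Pi_Kg=\e_K(q_K).$$
The vector $\Gamma\Delta_Kf$ is supported on the indices $J\subset K$. So for $K\subset K_0$ we may replace $\e_K(q)$ by $\e_{K_0}(q)$ in $H_K(q)$. By duality, Lemma \ref{l.reduce} then says that
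$$\sum_{K\subset K_0}H_K(q)\le(\eps\|\Gamma\|+CC'/\eps)^2\|\e_{K_0}(q)\|^2.$$
Lemmas \ref{l.orth} and \ref{l.ct} give $\|\Gamma\|\lesssim1+\eps\|\Gamma\|+C'/\eps$. Since $\|\Gamma\|$ is finite, a small choice of $\eps$ completes the induction.
\end{proof}

\section{Two weight estimates for smooth kernels on the sphere}\label{s.sphere}

Let $X$ be the unit sphere of $\C^m$, and put
$$\psi(x,y)=\tfrac14(1-\ip xy),\qquad\rho(x,y)=|\psi(x,y)|^{1/2}.$$
On $X$, the function $\rho$ is a geometrically doubling metric \cite[\S5.1]{Ru}. The diameter of $X$ is less than $1$, and $|x-y|\le3\rho(x,y)$. Balls $B(x,t)$ are closed.

Fix $s>0$, a function $F\in C^\infty(\C)$ supported in the closed unit disc, and an integer $l_1\ge0$. For $x\in\C^m$ and $y\in X$ let
$$K_l(x,y)=2^{ls}F(4^l\psi(x,y))\quad(0\le l\le l_1),\qquad K_l=0\quad(l>l_1).$$
Given finite measures $\sigma,\omega$ on $X$, define
$$T_lf=\int K_l(\cdot,y)f(y)\,d\sigma(y),\qquad T^k=\sum_{l\ge k}T_l,\qquad T=T^0.$$
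The adjoints of these operators, from $L^2(\omega)$ to $L^2(\sigma)$, have the same form.

\begin{theorem}\label{t.sphere}
Suppose that $\sigma(B)\omega(B)\le A^2t^{2s}$ for all balls $B$ of radius $t>0$. Suppose also that, for all $k\ge0$ and all balls $B$ of radius $2^{-k}$,
$$\int_B|T^k1|^2d\omega\le A^2\sigma(3B),\qquad\int_B|(T^k)^*1|^2d\sigma\le A^2\omega(3B).$$
Then $\|T\|_{L^2(\sigma)\to L^2(\omega)}\le CA$, where $C$ depends only on $m$, $s$ and $F$.
\end{theorem}

Rescaling $\omega$, we assume $A=1$. Covering by balls with bounded overlap gives two facts. First,
\begin{equation}\label{single}
\text{a kernel bounded by $t^{-s}1_{\{\rho\le Ct\}}$ defines an operator of norm $\lesssim1$.}
\end{equation}
Second, for every Borel set $E$,
\begin{equation}\label{cover}
\int_E|T^k1|^2d\omega\lesssim\sigma\{y:\dist(y,E)\le3\cdot2^{-k}\}.
\end{equation}

For $x\in X$ and $0<t\le1$, let $\Lambda_{x,t}$ be the linear map that multiplies $\C x$ by $t^2$ and its orthogonal complement by $t$. Let $R(x,t)=\{x+\Lambda_{x,t}\zeta:|\zeta|\le5\}$. This ellipsoid contains $B(x,t)$.

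\begin{lemma}\label{l.geom}
Use the coordinates $\zeta=\Lambda_{x,t}^{-1}(z-x)$.
\begin{enumerate}
\item If $t'\le t$ and $\rho(x,x')\le t$, then $R(x',t')$ lies in $\{|\zeta|\le C\}$, has diameter $\lesssim t'/t$, and contains a ball of radius $\gtrsim(t'/t)^2$.
\item On $\{|\zeta|\le C\}$, the function $K_l(\cdot,y)$ vanishes unless $\rho(x,y)\lesssim\max(t,2^{-l})$. If $t\le2^{-l}$, its $\zeta$-derivatives of order $\nu$ there are $O(2^{ls}(2^lt)^\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\Lambda_{x,t}^{-1}w|\simeq|w|/t+|\ip wx|/t^2$. Replacing $x$ by $x'$ changes this by a bounded factor, since $|x-x'|\le3t$. This gives (1). Part (2) follows from $|\ip{\Lambda_{x,t}\zeta}y|\le|\zeta|(t^2+3t\rho(x,y))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.sphere}]
Let $N=\|T\|$, which is finite. Fix unit vectors $f\in L^2(\sigma)$ and $g\in L^2(\omega)$. Put $\eps=1/(8s+8)$. The large integers $r$ and $r'$ will be chosen at the end.

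\emph{Step 1: random cubes.}
For each $k\ge1$, enumerate a maximal $2^{-k-2}$-separated set in $X$. Choose radii $t_k\in[2^{-k-2},2^{-k-1}]$ uniformly and independently. Partition $X$ by assigning each point to the first centre within distance $t_k$. Let $\DD_k$ be the common refinement of the first $k$ partitions, and $\DD_0=\{X\}$. Cubes of $\DD_k$ have diameter at most $2^{-k}$.

The $k$th partition splits $B(x,t)$ only if $t_k$ is within $t$ of the distance from $x$ to a centre. For $t\le2^{-k}$, boundedly many centres matter. Summing over the first $k$ partitions, we get
\begin{equation}\label{split}
\mathbb P\bigl(B(x,t)\text{ lies in no cube of }\DD_k\bigr)\lesssim2^kt.
\end{equation}

Take two independent such systems, $\DD$ for $f$ and $\DD'$ for $g$. Let $E_k$ be the $\sigma$-conditional expectation on $\DD_k$, and put $\Delta_{-1}=E_0$ and $\Delta_k=E_{k+1}-E_k$. Define $\Delta'_j$ in the same way from $\DD'$ and $\omega$.

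Call $J\in\DD'_j$ \emph{good} if, for every $0\le i\le j-r$, the $2^{-i-\eps(j-i)}$-neighbourhood of $J$ lies in a single cube of $\DD_i$. Good cubes of $\DD$ are defined symmetrically. Obtain $f^\circ$ and $g^\circ$ by deleting the martingale differences of the cubes that are not good. By \eqref{split} and independence,
$$\mathbb E\,|\ip{Tf}g-\ip{Tf^\circ}{g^\circ}|\lesssim2^{-\eps r/2}N.$$
Now $\ip{Tf^\circ}{g^\circ}$ is the limit of the square partial sums of $\ip{T\Delta_kf^\circ}{\Delta'_jg^\circ}$. We split such a finite sum into the ranges $|j-k|\le r$, $k<j-r$ and $j<k-r$. The last two are symmetric.

\emph{Step 2: comparable scales.}
Let $u=\Delta_kf^\circ$. Let $\Theta_k$ be the set of $x$ for which $B(x,2^{-k-r'})$ lies in no cube of $\DD_{k+1}$. For $l<k$, we use the mean zero of $u$ on the cubes of $\DD_k$, Lemma \ref{l.geom} for the adjoint kernel, and \eqref{single}. They give $\|T_lu\|\lesssim2^{l-k}\|u\|$. For $k\le l<l_0:=k+r'+2$ we have $\|T_lu\|\lesssim\|u\|$.

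Off $\Theta_k$ we have $T^{l_0}u=u\,T^{l_0}1$. We apply \eqref{cover} to $I\setminus\Theta_k$ for each $I\in\DD_{k+1}$. Altogether,
$$\|1_{X\setminus\Theta_k}Tu\|_{L^2(\omega)}\lesssim r'\|u\|.$$
On $\Theta_k$ we use $\|Tu\|\le N\|u\|$. Since $|\Delta'_jg^\circ|\le|\Delta'_jg|$, independence and \eqref{split} give
$$\mathbb E\|1_{\Theta_k}\Delta'_jg^\circ\|^2\lesssim2^{-r'}\mathbb E\|\Delta'_jg\|^2.$$
So the expected contribution of the range $|j-k|\le r$ is $\lesssim rr'+r2^{-r'/2}N$.

\emph{Step 3: reduction to the model.}
In Steps 3 and 4 the two systems are fixed, and constants may depend on $r$. The range $k<j-r$ contributes $\sum_{j\ge r}\ip{TE_{j-r}f^\circ}{\Delta'_jg^\circ}$.

Let $\mathcal J$ consist of the good cubes $J\in\DD'_j$, $j\ge r$, that occur in the finite sum with a nonzero martingale difference. Let $h_J$ be that difference, normalised in $L^2(\omega)$. The $h_J$ are orthonormal. Let $Q_J\in\DD_{j-r}$ be the cube containing $J$, and let $\omega_J=\omega(J)$.

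Choose a point $x_Q$ in every cube $Q$ of either system. Let $[\phi]_Q$ be the oscillation of $\phi$ on $R(x_Q,2^{-k})$, where $k$ is the generation of $Q$. On the space $\mathcal V$ of continuous functions on $\C^m$ define
$$e_J(\phi)=\int\phi\,\overline{h_J}\,d\omega,\qquad\text{so that}\quad|e_J(\phi)|\le\omega_J^{1/2}[\phi]_J.$$
It suffices to prove, for every $f\in L^2(\sigma)$, that
\begin{equation}\label{goal}
\sum_J|e_J(TE_{j-r}f)|^2\lesssim\|f\|^2,
\end{equation}
where $j$ always denotes the generation of $J$.

Suppose that $Q_J\subset I\in\DD_i$, and put $d=j-i\ge r$. By Lemma \ref{l.geom}, $[T_lu]_J\lesssim2^{ls+l-j}\|u\|_{L^1(\sigma)}$ for $l\le j$. Hence, for fixed $C$ and large $r$,
\begin{equation}\label{osc}
\sum_{l\le i+\eps d+C}[T_lu]_J\lesssim2^{is-d/2}\|u\|_{L^1(\sigma)}.
\end{equation}
If $u$ vanishes on $I$, then goodness and Lemma \ref{l.geom} show that $T_lu=0$ on $R(x_J,2^{-j})$ for $l>i+\eps d+C$. In that case \eqref{osc} bounds $[Tu]_J$.

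Now write
$$E_{j-r}f=\sum_{I\supset Q_J}(D_If)1_I+\sum_{Q_J\subset I\ne X}1_{\hat I\setminus I}\,(E_{j-r}f-f_{\hat I}).$$
Consider the terms of the second sum with a fixed value of $d=j-i$. We apply \eqref{osc}, the Cauchy--Schwarz inequality, and $\sigma(\hat I)\omega(\hat I)\lesssim2^{-2is}$. Their contribution to the left side of \eqref{goal} is at most a constant times
$$2^{-d}\sum_{i\ge1}\|(E_{i+d-r}-E_{i-1})f\|^2\le2^{-d}(d+1)\|f\|^2.$$
The square roots of these bounds are summable in $d$. The first sum contributes $\|\Gamma f\|^2$, where
$$c_{I,J}=e_J(T1_I),\qquad\phi_I=T1_{\hat I\setminus I}.$$

\emph{Step 4: the hypotheses of Theorem \ref{t.model}.}
We use finitely many generations of $\DD$, with $\ell(I)=2^{-i}$ for $I\in\DD_i$. Then \eqref{a2} holds. Fix an integer $\nu\ge3s+2$, and let $V$ be the space of polynomials in $z,\bar z$ of degree less than $\nu$. This space is invariant under affine changes of variable. So (M1), with $M=2\nu$, follows from Lemma \ref{l.geom}(1) and the equivalence of norms on $V/\C$.

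For (M2), let $I\in\DD_i$ and let $K\subset I$ lie in $\DD_{i+d_1}$. Let $Q_J\subset K$ and $d=j-i=d_1+d_2$. If $d_1=0$, use \eqref{osc}. Otherwise let $q_{I,K}\in V$ be the Taylor polynomial at $x_K$ of
$$\sum_{l\le i+d_1/2}T_l1_{\hat I\setminus I}.$$
By Lemma \ref{l.geom}, in the coordinates of $K$, the Taylor remainder has $J$-seminorm at most a constant times
$$\sigma(\hat I)\sum_{l\le i+d_1/2}2^{ls}2^{\nu(l-i-d_1)}2^{-d_2}\lesssim y_{\hat I}\,2^{-(s+1)d_1-d_2}.$$
The terms with $l>i+d_1/2$ vanish on $R(x_J,2^{-j})$ unless $d_1/2<\eps d+C$. In that case $(s+1)d_1\le d/4+C$, and by \eqref{osc} they contribute
$$\lesssim y_{\hat I}2^{-d/2}\lesssim y_{\hat I}2^{-(s+1)d_1-d_2/4}.$$
This proves (M2).

It remains to show that $\sum_{J\subset I}|c_{I,J}|^2\lesssim\sigma(I)$ for $I\in\DD_i$. Put $\delta(x)=\min(2^{-i},\dist(x,X\setminus I))$. Define $l=l(J)$ by $8\cdot2^{-l}\le\delta(x_J)<16\cdot2^{-l}$. Goodness gives $l\le i+\eps d+4\le j$. On $J$ we have
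$$T1_I=\sum_{l'<l}T_{l'}1_I+T^l1.$$
By \eqref{osc}, the first part contributes $\lesssim\sum_J2^{2is-d}\sigma(I)^2\omega(J)\lesssim\sigma(I)$. By Bessel's inequality and \eqref{cover},
$$\sum_{J:\,l(J)=l}|e_J(T^l1)|^2\lesssim\sigma\{4\cdot2^{-l}\le\delta\le20\cdot2^{-l}\}.$$
These sets lie in $I$ and have bounded overlap, which gives the required bound. So a constant multiple of $(e,c)$ is a system, and Theorem \ref{t.model} proves \eqref{goal}.

Collecting the estimates and taking the supremum over $f$ and $g$, we obtain
$$N\le C(2^{-\eps r/2}+r2^{-r'/2})N+C(r,r').$$
We choose first $r$ and then $r'$ so that the coefficient of $N$ is at most $1/2$.
\end{proof}

\section{Testing on reproducing kernels}\label{s.kernel}

We treat the Hardy and Bergman cases together by allowing measures on the closed ball. For $0<r<1$ put $P_r\mu(z)=P\mu(rz)$.

\begin{proposition}\label{p.closed}
Let $\gamma>0$, and let $\sigma,\omega$ be finite positive measures on $\overline\B$ satisfying \eqref{ber}. Suppose that, for each $a\in\B$, the limits as $r\to1$ of $P_r(k_a\sigma)$ and $P_r(k_a\omega)$ exist $\omega$-a.e.\ and $\sigma$-a.e.\ respectively, and satisfy \eqref{rkt}. Then
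$$\|P_r(u\sigma)\|_{L^2(\omega)}\lesssim(b+\tau)\|u\|_{L^2(\sigma)},\qquad0<r<1.$$
\end{proposition}

We may assume $b,\tau\le1$. Let $m=n+2$ and $s=2\gamma$. Move $\sigma$ and $\omega$ to the sphere $X\subset\C^m$ by the respective maps
$$w\mapsto(w,\sqrt{1-|w|^2},0),\qquad z\mapsto(z,0,\sqrt{1-|z|^2}).$$
This preserves $\ip zw$. It also preserves the functions $k_a$, if we identify $a$ with $(a,0,0)$. Put
$$S(x,t)=\int(t+\rho(x,y))^{-2s}d\sigma(y).$$

Suppose that $t\le1$ and that $B(x,4t)$ has positive mass for both measures. Then it contains the images of points $z,w$ with $1-|z|\le|1-\ip zw|\lesssim t^2$. So $\rho(x,\xi)\lesssim t$ for some $\xi\in\partial\B\times\{(0,0)\}$. The point $a=(1-t^2)\xi$ satisfies
\begin{equation}\label{ka}
1-|a|^2\simeq t^2,\qquad|k_a(y)|\simeq(t+\rho(x,y))^{-s}\quad(y\in X).
\end{equation}
For such balls, \eqref{ber} gives
\begin{equation}\label{tail}
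\omega(B(x,4t))\,S(x,t)\lesssim1.
\end{equation}
In particular $\sigma(B)\omega(B)\lesssim t^{2s}$ for all balls of radius $t$, so \eqref{single} is available.

Take a smooth real radial function $\chi$ on $\C$, equal to $1$ for $|\psi|\le1/2$ and to $0$ for $|\psi|\ge1$. Choose $F$ as in Section \ref{s.sphere}, with
$$F(\psi)=(4\psi)^{-\gamma}(\chi(\psi)-\chi(4\psi))\quad\text{for }\operatorname{Re}\psi\ge0.$$
For the moment we define $K_l$ and $T_l$ for all $l\ge0$, with no cutoff $l_1$. Write $\psi_r=\psi(rx,y)$, so that $|\psi_r|\ge|\psi(x,y)|/2$, and put
$$U_k(x)=\lim_{r\to1}\int(4\psi_r)^{-\gamma}\chi(4^k\psi_r)\,d\sigma(y).$$
The integrand vanishes for $\rho(x,y)>2\cdot2^{-k}$. Where the limits exist, $U_k-U_{k+1}=T_k1$.

\begin{lemma}\label{l.local}
The limit $U_k$ exists $\omega$-a.e. For every ball $B$ of radius $2^{-k}$,
$$\int_B|U_k|^2d\omega\lesssim\sigma(3B).$$
\end{lemma}

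\begin{proof}
Let $B=B(x_0,t)$ with $t=2^{-k}$. We first prove the weaker estimate
\begin{equation}\label{weak}
\int_{2B}|U_k|^2d\omega\lesssim t^{2s}S(x_0,t).
\end{equation}
It is trivial unless $4B$ has positive mass for both measures. In that case take $a$ as in \eqref{ka}, with $x=x_0$, and put $\phi=t^sk_a$. For $x\in2B$ we have $|\phi(x)|\simeq1$. If also $\rho(x,y)\le2t$, then $|\ip{y-x}a|\lesssim t\rho(x,y)$, and so $|\phi(y)-\phi(x)|\lesssim\rho(x,y)/t$. Write
\begin{align*}
P_r(\phi\sigma)(x)={}&\phi(x)\int(4\psi_r)^{-\gamma}\chi(4^k\psi_r)\,d\sigma\\
&+\int(4\psi_r)^{-\gamma}\chi(4^k\psi_r)(\phi(y)-\phi(x))\,d\sigma\\
&+\int(4\psi_r)^{-\gamma}(1-\chi(4^k\psi_r))\,\phi\,d\sigma.
\end{align*}
The second integrand is dominated by a constant times $\sum_{l\ge k-1}2^{k-l}2^{ls}1_{\{\rho\le2^{-l}\}}$. By \eqref{single}, the integral of this majorant has norm $\lesssim\sigma(4B)^{1/2}$ in $L^2(2B,\omega)$. In particular the second integral converges $\omega$-a.e. The third converges to a limit of size $\lesssim t^sS(x_0,t)$. So $U_k$ exists $\omega$-a.e.\ on $2B$, and \eqref{weak} follows from \eqref{rkt} and \eqref{tail}.

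We remove the tail by a covering argument in the manner of Cartan's lemma. Put $\mu=\sigma(3B)$, $S=S(x_0,t)$ and $t_0=(\mu/S)^{1/(2s)}$. We may assume $\mu>0$ and $\omega(B)>0$. If $t_0\ge t$, then \eqref{weak} suffices, so assume $t_0<t$. Define
$$h(u)=\mu\,(u/t_0)^{3s/2}.$$
For $x\in B$ let $l(x)$ be the least $l\ge k$ with $\sigma(B(x,2^{-l}))>h(2^{-l})$, or $\infty$ if there is none. Then $2^{-l(x)}<t_0$, and
\begin{equation}\label{upper}
\sum_{k\le l<l(x)}|T_l1(x)|\lesssim\sum_l2^{ls}\min(\mu,h(2^{-l}))\lesssim\mu t_0^{-s}=(\mu S)^{1/2}.
\end{equation}
By \eqref{tail}, the square of this bound has $\omega$-integral $\lesssim\mu$ over $B$. If $l(x)=\infty$, then $U_k(x)=\sum_{l\ge k}T_l1(x)$ by dominated convergence, and \eqref{upper} bounds $U_k(x)$.

From the balls $B(x,2^{-l(x)})$ with $l(x)<\infty$, select disjoint balls $B_i=B(x_i,t_i)$ greedily, in order of decreasing radius. Here $t_i=2^{-l_i}$ and $l_i=l(x_i)$. Every $x$ with $l(x)<\infty$ lies in some $2B_i$ with $l_i\le l(x)$. For such $x$, the difference $U_k(x)-U_{l_i}(x)$ is bounded by \eqref{upper}. The minimality of $l_i$ gives
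$$t_i^{2s}S(x_i,t_i)\lesssim t_i^{2s}\Bigl(S+\sum_{k\le l<l_i}2^{2ls}h(2^{-l})\Bigr)\lesssim\mu(t_i/t_0)^{2s}+h(t_i)\lesssim\sigma(B_i).$$
By \eqref{weak}, $\sum_i\int_{2B_i}|U_{l_i}|^2d\omega\lesssim\sum_i\sigma(B_i)\le\mu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.closed}]
Choose $l_1\ge0$ with $4^{-l_1}\simeq1-r$, and use it as the cutoff in Section \ref{s.sphere}. For $k\le l_1$ we have $T^k1=U_k-U_{l_1+1}$. Let $B$ have radius $2^{-k}$. We apply Lemma \ref{l.local} to $B$, and to a boundedly overlapping cover of $B$ by balls of radius $2^{-l_1-1}$ centred in $B$. This gives $\int_B|T^k1|^2d\omega\lesssim\sigma(3B)$. The kernels $K_l$ are Hermitian on $X\times X$, so the dual estimate follows by symmetry. Theorem \ref{t.sphere} gives $\|T\|\lesssim1$.

The kernel of $T$ is $(4\psi)^{-\gamma}(1-\chi(4^{l_1+1}\psi))$. It differs from the kernel $(4\psi_r)^{-\gamma}$ of $P_r$ by at most a constant times
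$$\frac{1-r}{(1-r+\rho^2)^{\gamma+1}}\lesssim\sum_{0\le l\le l_1}4^{l-l_1}2^{ls}1_{\{\rho\le2^{-l}\}}.$$
By \eqref{single}, the difference is a bounded operator, uniformly in $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.meas}]
Sufficiency follows from Proposition \ref{p.closed} and Fatou's lemma.

Conversely, let $N$ be the norm of the operator. Pairing with functions of compact support in $\B$ shows that its adjoint is $u\mapsto P(u\omega)$. So \eqref{rkt} holds with $\tau=N$. For \eqref{ber} we use a standard argument, as in \cite{Pa,SZ}. Let $\varphi$ be the involution of $\B$ that exchanges $0$ and $a$. By \cite[Theorem 2.2.2]{Ru},
$$(1-|a|^2)^\gamma k_a(z)\overline{k_a(w)}=(1-\ip{\varphi(z)}{\varphi(w)})^\gamma K(z,w).$$
The Taylor coefficients of $(1-\zeta)^\gamma$ are absolutely summable. Each power $\ip{\varphi(z)}{\varphi(w)}^j$ has the form $\sum_\alpha p_\alpha(z)\overline{p_\alpha(w)}$, with $p_\alpha$ holomorphic and $\sum_\alpha|p_\alpha|^2\le1$. By the Cauchy--Schwarz inequality, multiplying $K$ by this power gives an operator of norm at most $N$. So the rank one operator with the kernel on the left has norm $\lesssim N$, which is \eqref{ber}.
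\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
We may assume $f,g\ne0$. Put $\sigma=|g|^2v$ and $\omega=|f|^2v$. Then $T_fT_g^*(gu)=fP(u\sigma)$ and $\|gu\|=\|u\|_{L^2(\sigma)}$. Since $gk_z\in\HH_\gamma$, the operator $T_fT_g^*$ annihilates $\HH_\gamma^\perp$. Moreover $T_fT_g^*k_w=\overline{g(w)}fk_w$.

If $T_fT_g^*$ is bounded, the last formula shows that its adjoint is $T_gT_f^*$. This gives the two tests. The argument just given for \eqref{ber}, applied to the functions $fP(u\sigma)\in\HH_\gamma$, gives $b_{f,g}\lesssim\|T_fT_g^*\|$.

Conversely, assume (2). If $\gamma=n$, then $f$ and $fP(k_a\sigma)$ belong to the Hardy space, so $P(k_a\sigma)$ has radial limits $\omega$-a.e. The same holds with $f$ and $g$ exchanged. Thus Proposition \ref{p.closed} applies for every $\gamma\ge n$. Let $h$ be a finite combination of reproducing kernels, and take $u=h/g$. Then $P(u\sigma)$ is again such a combination, so it is continuous on $\overline\B$. Letting $r\to1$ gives $\|T_fT_g^*h\|\lesssim(b_{f,g}+\tau)\|h\|$. Such $h$ are dense in $\HH_\gamma$.
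\end{proof}

\section{A counterexample to Sarason's conjecture on the ball}\label{s.false}

In the last two sections we use $\|z^\alpha\|^2=\alpha!/(\gamma)_{|\alpha|}$, where $(x)_j=x(x+1)\cdots(x+j-1)$.

\begin{proof}[Proof of Theorem \ref{t.false}]
Let $q(z)=2z_1z_2$ and $\beta=\gamma-\frac12>1$. Then $|q(z)|\le|z|^2$ and $\|q^j\|^2\simeq(j+1)^{1-\beta}$. So for $G$ holomorphic on the unit disc,
\begin{equation}\label{disc}
\|G\circ q\|^2\simeq\int_{|x|<1}|G(x)|^2(1-|x|^2)^{\beta-2}\,dA(x).
\end{equation}
Put $r_j=1-2^{-8^j}$ and
$$G(x)=\sum_{j\ge1}2^{-j}\frac{(1-r_j)^{\beta/2}}{(1-r_jx)^\beta},\qquad g=G\circ q,\qquad f=(1-q)^{\beta/2}.$$
By \eqref{disc}, $g\in\HH_\gamma$. Also $|g|^2\lesssim|1-q|^{-\beta}$, because $|1-r_jx|\ge\max(1-r_j,|1-x|/2)$.

We first verify \eqref{sar}. For $z,a\in\overline\B$,
\begin{equation}\label{lip}
|1-q(z)|\lesssim|1-q(a)|+|1-\ip za|.
\end{equation}
Indeed, with $a^*=(\bar a_2,\bar a_1,0,\dots,0)$,
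$$q(z)=q(a)+2\ip{z-a}a+2\ip{z-a}{a^*-a}+q(z-a).$$
Here $|\ip{z-a}a|\le3|1-\ip za|$, $|z-a|^2\le2|1-\ip za|$ and $|a^*-a|^2\le2|1-q(a)|$.

Fix $a\in\B$, and put $t=1-|a|^2$ and $\delta=|1-q(a)|\ge t$. We use \eqref{lip} and the estimate $\int|1-\ip za|^{-\gamma-1/2}dv\simeq t^{-1/2}$ from \cite[Proposition 1.4.10]{Ru}. They give
$$t^\gamma\|fk_a\|^2\lesssim\delta^\beta+t^{\gamma-1/2}\lesssim\delta^\beta.$$

Let $E=\{z:|1-q(z)|<c\delta\}$, with $c$ small. The complement of $E$ contributes $\lesssim\delta^{-\beta}$ to $t^\gamma\|gk_a\|^2$. On $E$ we have $|z_1|\ge1/4$. By \eqref{lip}, with the two points exchanged, we also have $|1-\ip za|\gtrsim\delta$ on $E$. The set $E$, the function $g$ and the measure $v$ are invariant under
$$R_\theta z=(e^{i\theta}z_1,e^{-i\theta}z_2,z_3,\dots,z_n).$$
For $z\in E$, the bound $|z-a|^2\le2|1-\ip za|$ shows that there is $\theta_0$ with
$$|1-\ip{R_\theta z}a|\gtrsim\delta+|e^{i\theta}-e^{i\theta_0}|^2.$$
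Averaging in $\theta$, we find
$$t^\gamma\int_E|gk_a|^2dv\lesssim t^\gamma\delta^{1/2-2\gamma}\|g\|^2\lesssim\delta^{-\beta}.$$
Hence $b_{f,g}<\infty$.

Now let $r=r_j$ and $a=\sqrt{r/2}\,(1,1,0,\dots,0)$. Let $h$ be the average of $k_{R_\theta a}$ over $\theta$. Then $T_fT_g^*h=G(r)fh$, and $h=H\circ q$, where
$$H(x)=\sum_{i\ge0}\frac{r^ix^i}{\|q^i\|^2}\simeq(1-rx)^{-\beta}\quad\text{for }0\le x<1.$$
Thus $\|h\|^2=H(r)\simeq(1-r)^{-\beta}$. Also $G(r)^2\gtrsim4^{-j}(1-r)^{-\beta}$. We apply \eqref{disc} and the submean inequality on the disjoint discs with centre $1-2^{-k}$ and radius $2^{-k-2}$. This gives
$$\|fh\|^2\gtrsim\sum_{1\le k\le8^j}2^{-2k\beta}H(1-2^{-k})^2\gtrsim8^j.$$
Therefore $\|T_fT_g^*h\|^2\gtrsim2^j\|h\|^2$, and $T_fT_g^*$ is unbounded.
\end{proof}

\section{\texorpdfstring{$P$ and $P^+$}{P and P+} are not equivalent on the ball}\label{s.plus}

\begin{proof}[Proof of Theorem \ref{t.plus}]
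Here $\gamma=n+1$. Put $N_j=2^{32^j}$ and
$$f=z_2^n,\qquad g=\sum_{j\ge1}2^{-j}N_j^{n/2}z_1^{N_j}.$$
Since $\|z_1^N\|^2\le n!\,N^{-n}$, the function $g$ lies in the Bergman space.

The operator $T_fT_{z_1^N}^*$ maps $z_1^Nz^\alpha$ to a multiple of $z_2^nz^\alpha$, and annihilates the other monomials. So its squared norm is
$$\sup_\alpha\frac{\|z_1^Nz^\alpha\|^2\|z_2^nz^\alpha\|^2}{\|z^\alpha\|^4}=\sup_\alpha\frac{(\alpha_1+1)_N}{(|\alpha|+n+1)_N}\cdot\frac{(\alpha_2+1)_n}{(|\alpha|+n+1)_n}.$$
With $L=\alpha_1+\alpha_2+n$, the first factor is at most
$$\prod_{i=\alpha_1+1}^L\frac i{i+N}\le\Bigl(1+\frac NL\Bigr)^{-\alpha_2-n}\le\binom{\alpha_2+n}n^{-1}\frac{L^n}{N^n}.$$
The second is at most $n!\binom{\alpha_2+n}nL^{-n}$. Hence $\|T_fT^*_{z_1^N}\|^2\le n!\,N^{-n}$, and $\|T_fT_g^*\|\le\sqrt{n!}$.

Write $P^+u=\int|K(\cdot,w)|u(w)\,dv(w)$, so that $P^+_{f,g}|g|=|f|P^+(|g|^2)$. The average of $|g|^2$ over rotations of the first coordinate is $\sum_j4^{-j}N_j^n|w_1|^{2N_j}$. These rotations commute with $P^+$ and fix $f$. By Minkowski's inequality, for each $j$ and $N=N_j$,
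$$\bigl\|P^+_{f,g}|g|\bigr\|\ge4^{-j}\bigl\|f\,P^+(N^n|w_1|^{2N})\bigr\|.$$

Let $z\in\B$ with $t=1-|z_1|^2\in[1/N,1/2]$. The set
$$\{w\in\B:1-|w_1|^2\le1/N,\ |\arg(w_1\bar z_1)|\le t\}$$
has measure $\simeq tN^{-n}$. On it, $|w_1|^{2N}\ge1/4$ and $|1-\ip zw|\lesssim t$. So $P^+(N^n|w_1|^{2N})(z)\gtrsim t^{-n}$. For fixed $z_1$, the integral of $|z_2|^{2n}$ over the other variables is $\simeq t^{2n-1}$. Consequently
$$\bigl\|P^+_{f,g}|g|\bigr\|^2\gtrsim16^{-j}\int_{1/N_j}^{1/2}\frac{dt}t\simeq2^j$$
for every $j$. Thus $P^+_{f,g}|g|\notin L^2(v)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{APR} A. Aleman, S. Pott and M. C. Reguera, \emph{Sarason conjecture on the Bergman space}, arXiv:1304.1750.
\bibitem{BCTW} K. Bickel, A. Culiuc, S. Treil and B. D. Wick, \emph{Two weight estimates with matrix measures for well localized operators}, Trans. Amer. Math. Soc. 371 (2019).
\bibitem{Cr} D. Cruz-Uribe, \emph{The invertibility of the product of unbounded Toeplitz operators}, Integral Equations Operator Theory 20 (1994).
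\bibitem{CT} A. Culiuc and S. Treil, \emph{The Carleson embedding theorem with matrix weights}, Int. Math. Res. Not. (2019).
\bibitem{HM} T. Hyt\"onen and H. Martikainen, \emph{Non-homogeneous $Tb$ theorem and random dyadic cubes on metric measure spaces}, J. Geom. Anal. 22 (2012).
\bibitem{La} M. T. Lacey, \emph{Two-weight inequality for the Hilbert transform: a real variable characterization, II}, Duke Math. J. 163 (2014).
\bibitem{LSSU} M. T. Lacey, E. T. Sawyer, C.-Y. Shen and I. Uriarte-Tuero, \emph{Two-weight inequality for the Hilbert transform: a real variable characterization, I}, Duke Math. J. 163 (2014).
\bibitem{LSSUW} M. T. Lacey, E. T. Sawyer, C.-Y. Shen, I. Uriarte-Tuero and B. D. Wick, \emph{Two weight inequalities for the Cauchy transform from $\mathbb R$ to $\C_+$}, arXiv:1310.4820.
\bibitem{LW} M. T. Lacey and B. D. Wick, \emph{Two weight inequalities for Riesz transforms: uniformly full dimension weights}, arXiv:1312.6163.
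\bibitem{LSSW} J. Li, C.-Y. Shen, E. Sawyer and B. Wick, \emph{Two-weight $T1$ theorem for fractional Riesz transforms: one measure supported on a $C^{1,\mathrm{Dini}}$ curve}, arXiv:2610.16123.
\bibitem{Na} F. Nazarov, \emph{A counterexample to Sarason's conjecture}, preprint, 1997.
\bibitem{NTV1} F. Nazarov, S. Treil and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. 190 (2003).
\bibitem{NTV2} F. Nazarov, S. Treil and A. Volberg, \emph{Two weight inequalities for individual Haar multipliers and other well localized operators}, Math. Res. Lett. 15 (2008).
\bibitem{Pa} J.-D. Park, \emph{Bounded Toeplitz products on the Bergman space of the unit ball in $\C^n$}, Integral Equations Operator Theory 54 (2006).
\bibitem{RSW} R. Rahm, E. T. Sawyer and B. D. Wick, \emph{Weighted Alpert wavelets}, J. Fourier Anal. Appl. 27 (2021).
\bibitem{Ru} W. Rudin, \emph{Function theory in the unit ball of $\C^n$}, Springer, 1980.
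\bibitem{Sa} D. Sarason, \emph{Products of Toeplitz operators}, in Linear and Complex Analysis Problem Book 3, Lecture Notes in Math. 1573, Springer, 1994.
\bibitem{Saw1} E. T. Sawyer, \emph{Energy conditions and twisted localizations of operators}, arXiv:1801.03706.
\bibitem{Saw2} E. T. Sawyer, \emph{A $T1$ theorem for general Calder\'on--Zygmund operators with comparable doubling weights, and optimal cancellation conditions}, J. Anal. Math. 146 (2022).
\bibitem{SZ} K. Stroethoff and D. Zheng, \emph{Bounded Toeplitz products on Bergman spaces of the unit ball}, J. Math. Anal. Appl. 325 (2007).
\bibitem{Tc} E. Tchoundja, \emph{Carleson measures for the generalized Bergman spaces via a $T(1)$-type theorem}, Ark. Mat. 46 (2008).
\bibitem{VW} A. Volberg and B. D. Wick, \emph{Bergman-type singular integral operators and the characterization of Carleson measures for Besov--Sobolev spaces on the complex ball}, Amer. J. Math. 134 (2012).
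\end{thebibliography}
\end{document}
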